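# Uniform convergence of convolution statistics for the representation function of a set of integers

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $r(n)$ count the representations of $n$ as a sum of two elements of a set of positive integers. Erdős conjectured that $r(n)/\log n$ cannot converge to a finite positive limit. We show that every such limit occurs. We write $r(n)$ as a von Mises statistic in independent Bernoulli variables, each of which selects a large collection of integers. Up to a negligible remainder, only $x^{o(1)}$ different statistics appear as $n$ runs up to $x$. This gives a uniform law of large numbers. The collections are built from parabolas over finite fields and a colouring by norm forms.

## 1. Introduction

The convolution of a random measure with itself is a statistic of degree two. Its uniform behaviour depends on the size of its class of kernels, which can be much smaller than the set of arguments suggests. Schick and Wefelmeyer [14] study a density that is a convolution. They estimate it by a local von Mises statistic and obtain the same rate in the sup-norm as at a single point. We study a similar statistic for a question in additive number theory.

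For a set $A$ of positive integers, put
$$r(n)=|\{(a,b)\in A^2:a+b=n\}|.$$
Erdős [6] proved that $r(n)$ can stay between two positive multiples of $\log n$ for all large $n$. He conjectured that $r(n)/\log n\to c$ is impossible for $0<c<\infty$; see the introduction of Erdős and Sárközy [8] and Problem 66 in [1]. We disprove this conjecture for every $c$. More generally, we obtain $r(n)\sim F(n)$ under the following assumption, in which $\eta$ is a fixed function that tends to zero and is specified in Section 3.

**(F)** The function $F$ is positive and nondecreasing, $F(2x)/F(x)\to1$, and $\eta(x)\log x\le F(x)=O(\log x)$ for large $x$.

The usual construction includes the integers $a$ independently, with probabilities
$$\varphi(a)=\Big(\frac{F(a)}{\pi a}\Big)^{1/2}.$$
Then $r(n)/2$ is approximately Poisson with mean $F(n)/2$. For $F(n)=c\log n$, a small relative deviation $\epsilon$ has probability roughly $n^{-c\epsilon^2/4}$. These probabilities are not summable.

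We keep deviation probabilities of this size and reduce the number of events. We restrict most digits of $a$, in a suitable number system, to special coloured sets. One Bernoulli variable then decides all integers that have the same colours in these places and the same digits elsewhere. The resulting statistic sees a restricted digit of $n$ only through the colours of its representations, and few lists of colours occur.

Section 2 constructs the digit sets. Section 3 constructs $A$ and gives the main result, Theorem 2. The properties of the colouring and of the number system are established in Sections 4 and 5. Theorem 2 rests on statements (3.2)–(3.4), which are verified in Sections 6–8.

Local statistics of degree two were introduced into density estimation by Frees [10]. From [10] we take the point of view, but no theorem. Erdős and Sárközy [8] showed that $r(n)-F(n)=o(F(n)^{1/2})$ is impossible for increasing unbounded $F(n)=o(n/\log^2n)$. They also attained the error $O((F(n)\log n)^{1/2})$ for regular and sufficiently large $F$. This gives an asymptotic formula only if $F(n)/\log n\to\infty$. For partial sums of $r$, see Erdős and Fuchs [7] and Yang and Zhao [16]. For statements outside a set of density zero, see Kuang and Wang [12].

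Several of our tools come from earlier work. Unions of parabolas, the balancing of their quadratic characters, and the passage to cyclic groups go back to Ruzsa [13]; see also [3] and [5]. Jain, Pham, Sawhney and Zakharov [11] use such sets as digits to obtain an explicit basis with $r(n)=n^{o(1)}$. Colourings without symmetrically coloured progressions are studied by Deng, Tidor and Zhao [4]. Combining layered field norms with a colouring that controls carries is, as we recall it, due to Shi and Dong [15]. We prove the version we need, which allows algebraic dilations. The bound for disjoint edges in Section 8 is that of Erdős and Tetali [9].

The colouring is essential to our argument. A point in the sum of two parabolas usually has two representations. If these had the same colours, then $D$ digits would produce $2^D$ representations that are selected together, and concentration would be lost. Our convergence is very slow, and the argument does not decide the Erdős–Turán conjecture that $r$ is unbounded for every basis.

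## 2. Cyclic groups

Let $B\subset\{0,\dots,M-1\}$, let $h$ be a colouring of $B$, and put $K=|B|^2/M$. A *representation* of a residue $n$ is a pair $(a,b)\in B^2$ with $a+b\equiv n \pmod M$. Its colour is $(h(a),h(b))$. It is *simple* if no other representation of $n$ has this colour. The *pattern* of $n$ is the set of triples
$$\big(h(a),\,h(b),\,\mathbf 1[a+b\ge M]\big)$$
arising from its simple representations. We call $(B,h)$ a *$\delta$-regular digit set* with modulus $M$ if the following hold.

**(D1)** We have $1\le K\le M^\delta$, and every residue has between $(1-\delta)K$ and $(1+\delta)K$ representations.

**(D2)** For every residue, each colour occurs in at most two representations, and at most $\delta K$ representations are not simple.

**(D3)** There are at most $M^\delta$ colours of elements and at most $M^\delta$ patterns.

To construct such sets, fix a large integer $N$ and put
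$$\varepsilon=1/N,\qquad k=N^7,\qquad \ell=Nk .$$
In this section and in Section 4, constants $C$ depend only on $N$. The constants in $O(\varepsilon)$ are absolute.

By the Chinese remainder theorem there is a set $\Lambda$ of $\ell$ consecutive positive integers, each divisible exactly once by its own prime greater than $\ell$. Thus $-1$ and the elements of $\Lambda$ are multiplicatively independent modulo squares. For independent random signs $\sigma_\lambda$, the sum $\sum_{\lambda+\mu=s}\sigma_\lambda\sigma_\mu$ has second moment at most $3\ell$. We can therefore fix signs with
$$\sum_s\Big|\sum_{\lambda+\mu=s}\sigma_\lambda\sigma_\mu\Big|\le4\ell^{3/2}\le\varepsilon\ell^2. \tag{2.1}$$

Let $\mathcal O$ be the ring obtained from $\mathbb Z$ by adjoining elements $\rho_\lambda$ subject to $\rho_\lambda^2=\sigma_\lambda\lambda$. It is an order in a number field of degree $2^\ell$. Let $\mathcal P$ be the set of primes congruent to $3$ modulo $4$ at which each $\lambda$ has Legendre symbol $\sigma_\lambda$. By quadratic reciprocity and the prime number theorem for progressions, $\mathcal P$ meets $[x,2x]$ for all large $x$. Choose a large $P\in\mathcal P$ and then $q\in\mathcal P$ with
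$$P^{1/k^3}\le q\le2P^{1/k^3}.$$
There are ring homomorphisms from $\mathcal O$ onto $\mathbb F_P$ and $\mathbb F_q$. We fix one of each.

Let $D$ be the least common multiple of the numbers $\lambda(\lambda+\mu)$, and let $\mathcal C\subset\mathcal O$ consist of the elements
$$c_{\lambda\mu}=\frac{D\rho_\lambda\rho_\mu}{\lambda(\lambda+\mu)},\qquad \lambda,\mu\in\Lambda .$$
For fixed $s=\lambda+\mu$ these are distinct, because $|c_{\lambda\mu}^2|=D^2\mu/(\lambda s^2)$. In Section 4 we prove the following statement for large $P$.

**(C)** There are a colouring $g$ of $\mathbb F_P$ with at most $Cq$ colours and a nonempty set $Z=-Z\subset\mathbb F_P$ with
$$|Z|\le CPq^{-k^2},\qquad |Z+Z|\le C|Z|,$$
that have this property. If $x,z\in\mathbb F_P$ and $g(x+cz)=g(x-cz)$ for $2k$ different $c\in\mathcal C$, then $cz\in Z$ for each of these $c$.

For $(u,v)\in\mathbb F_P^2$ consider the equation
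$$\lambda(x,x^2)+\mu(x',x'^2)=(u,v). \tag{2.2}$$
Write $s=\lambda+\mu$ and $\Delta_s=sv-u^2$. The solutions are
$$x=\frac us+y,\qquad x'=\frac us-\frac\lambda\mu\,y,\qquad\text{where}\quad y^2=\frac{\mu\Delta_s}{\lambda s^2}. \tag{2.3}$$
Their number is $1+\sigma_\lambda\sigma_\mu\chi(\Delta_s)$, with $\chi$ the quadratic character. By (2.1), the total over all $(\lambda,\mu)$ differs from $\ell^2$ by at most $\varepsilon\ell^2$.

Say that $(\lambda,\mu)$ *collides* at $(u,v)$ if (2.2) has two solutions with the same $g(x)$. Call $s$ *degenerate* if at least $2k$ pairs with sum $s$ collide. Call $(u,v)$ *exceptional* if at least $k$ values of $s$ are degenerate. At any other point, the number of colliding pairs is at most
$$k\ell+2\ell\cdot2k=5\varepsilon\ell^2 . \tag{2.4}$$

We show that there are at most $CP^{3/2}$ exceptional points. Let $s$ be degenerate. Then $\Delta_s\ne0$, and since $\chi(-1)=-1$ there is a $z$ with $(Dz)^2=\chi(\Delta_s)\Delta_s$. Each colliding pair with sum $s$ has $\sigma_\lambda\sigma_\mu=\chi(\Delta_s)$, so its two values of $y$ are $\pm c_{\lambda\mu}z$. By (C), these lie in $Z$. At an exceptional point there are therefore pairs $(\lambda_i,\mu_i)$ with distinct sums $s_i$, and elements $y_i\in Z$, such that
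$$y_i^2=\frac{\mu_i}{\lambda_is_i}\Big(v-\frac{u^2}{s_i}\Big),\qquad i=1,\dots,k. \tag{2.5}$$

Fix these pairs and fix $u\neq0$. The right-hand sides of (2.5) are linear in $v$ and have distinct roots. Their square roots generate an extension of $\overline{\mathbb F}_P(v)$ of degree $2^k$, in which the signs of the $y_i$ can be changed independently. Hence (2.5) defines an absolutely irreducible curve $\mathcal X$ of degree at most $2^k$, and no nonzero linear form in $y_1,\dots,y_k$ is constant on it.

We use the Weil–Bombieri bound [2]. It says that if a linear form $f$ is nonconstant on an absolutely irreducible affine curve over $\mathbb F_P$, then the sum of $e^{2\pi if/P}$ over the rational points is $O(P^{1/2})$. The constant depends only on the degree and the ambient dimension.

The function $\psi=|Z|^{-1}\mathbf 1_{Z+Z}*\mathbf 1_Z$ majorizes $\mathbf 1_Z$. Its mean is $|Z+Z|/P\le Cq^{-k^2}$. By the Cauchy–Schwarz inequality and Parseval's identity, the absolute values of its Fourier coefficients sum to at most $(|Z+Z|/|Z|)^{1/2}\le C$. The curve has at most $2^kP$ rational points. Fourier expansion now gives
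$$\sum_{\mathcal X(\mathbb F_P)}\psi(y_1)\cdots\psi(y_k)\le CPq^{-k^3}+CP^{1/2}\le CP^{1/2}.$$
Summing over $u$ and the pairs, and adding the $P$ points with $u=0$, proves the claimed bound.

Next choose independent uniform $\theta_1,\dots,\theta_N\in\mathbb F_P^2$. Given $w\in\mathbb F_P^2$, call $(i,i')$ exceptional if $w-\theta_i-\theta_{i'}$ is exceptional. Five given pairs with disjoint index sets are all exceptional with probability at most $CP^{-5/2}$. There are $P^2$ points $w$, so we can fix the $\theta_i$ such that this never happens. For each $w$, some set of at most eight indices then meets every exceptional pair. Hence there are at most $16N$ exceptional pairs.

Combining this with (2.4), we see that for every $w$ the equation
$$\theta_i+\lambda(x,x^2)+\theta_{i'}+\mu(x',x'^2)=w \tag{2.6}$$
has $(1+O(\varepsilon))N^2\ell^2$ solutions $(i,\lambda,x,i',\mu,x')$. Of these, $O(\varepsilon)N^2\ell^2$ come from colliding pairs.

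We now pass to a cyclic group. A *class* is a triple $\kappa=(i,\lambda,\nu)$ with $1\le i\le N$, $\lambda\in\Lambda$ and $0\le\nu<N$. There are $J=N^2\ell$ classes. Partition $\{0,\dots,R-1\}$ into sets $\mathcal T_\kappa$ such that, for all $\kappa,\kappa'$, every residue modulo $R$ has $(1+O(\varepsilon))R/J^2$ representations in $\mathcal T_\kappa+\mathcal T_{\kappa'}$. By Hoeffding's inequality, a random partition does this for some large $R$ depending only on $N$.

Put $M=RP^2$. Let $B$ consist of the integers
$$a=X+PY+P^2T,\qquad T\in\mathcal T_\kappa,$$
where $\kappa=(i,\lambda,\nu)$ is a class and $(X,Y)\in\{0,\dots,P-1\}^2$ represents $\theta_i+\lambda(x,x^2)+(0,\nu)$ for some $x\in\mathbb F_P$. The integer $a$ determines $T$, $\kappa$ and $x$. Define
$$h(a)=\big(T,\lfloor2X/P\rfloor,g(x)\big).$$

Let $n=u+Pv+P^2T_0$ with $0\le u,v<P$ and $0\le T_0<R$. The congruence $a+b\equiv n\pmod{P^2}$ means that
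$$X+X'=u+\iota P\quad\text{and}\quad Y+Y'+\iota\equiv v\pmod P$$
for some $\iota\in\{0,1\}$. Call $(\kappa,x,\kappa',x')$ a *partial solution* if this holds. Let $N_\iota(w)$ count the solutions of (2.6) with carry $\iota$ in the first coordinate. The number of partial solutions is
$$\sum_{\nu,\nu'}\big[N_0(u,v-\nu-\nu')+N_1(u,v-\nu-\nu'-1)\big]=(1+O(\varepsilon))J^2,$$
because shifting $\nu$ by one in the second sum changes only $2N$ terms. Each partial solution has $(1+O(\varepsilon))R/J^2$ completions $(T,T')$. So every residue has $(1+O(\varepsilon))R$ representations. Their average number is $K$, which gives (D1) for large $N$ and $P$.

Two representations of $n$ with the same colour have the same $T,T'$, and hence the same classes. Their sums $X+X'$ differ by less than $P$, so they have the same $\iota$. They are thus the two solutions of one equation (2.2), and its pair $(\lambda,\mu)$ collides. Summing over $\nu,\nu',\iota$, we find $O(\varepsilon)J^2$ partial solutions of this kind, and $O(\varepsilon)R$ representations. This gives (D2).

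There are at most $Cq$ colours. The pattern of $n$ is determined by $T_0$ and a list of at most $4J^2$ partial solutions. For each entry we need only the classes, the two bits $\lfloor2X/P\rfloor$ and $\lfloor2X'/P\rfloor$, the carry into the third place, and $g(x),g(x')$. Since $J^2=N^6k^2$, the number of patterns is at most
$$Cq^{8J^2}\le CP^{8N^6/k}=CP^{8\varepsilon}.$$
This gives (D3). We have proved the following result.

**Theorem 1.** *For every $\delta>0$ and every sufficiently large $x$ there is a $\delta$-regular digit set with modulus in $[x,4x]$.*

## 3. The integers

By Theorem 1 there are $x_0\ge3$ and a nonincreasing function $\delta(x)\le1/2$ tending to zero such that, for each $x\ge x_0$, some $\delta(x)$-regular digit set has modulus in $[x,4x]$. Choose positive integers $t_j\to\infty$ with $t_j\le t_{j+1}\le t_j+1$, growing so slowly that
$$\delta(j)+1/j\le\exp\big(-2\cdot3^{t_j^2}\big)\qquad\text{for large }j. \tag{3.1}$$

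Put $Q_0=1$. Given $Q_{j-1}$, set $x_j=\max(x_0,Q_{j-1}^{1/t_j})$ and choose a $\delta(x_j)$-regular digit set $(B_j,h_j)$ with modulus $M_j\in[x_j,4x_j]$. Write
$$Q_j=M_1\cdots M_j,\qquad L_j=\log Q_j,\qquad K_j=|B_j|^2/M_j .$$
Every positive integer has an expansion $a=\sum_{d\ge1}a_dQ_{d-1}$ with $0\le a_d<M_d$. A number in $[Q_{j-1},Q_j)$ has *level* $j$. The function in (F) is $\eta(x)=t_j^{-1/4}$ for $x$ of level $j$.

Let $l_j$ be the largest $l$ with $L_l\le t_j^{-1/2}L_j$. The *window* of level $j$ is
$$W_j=\{d:l_j<d\le j-4\}.$$
Fix a large $j_0$. An integer $a$ of level $j$ is *admissible* if $j\ge j_0$ and $a_d\in B_d$ for all $d\in W_j$. Its *type* $\tau(a)$ consists of $j$, the colours $h_d(a_d)$ for $d\in W_j$, and the digits $a_d$ for $d\notin W_j$.

For $a$ of level $j\ge j_0$, let $a^*$ be $a$ rounded down to a multiple of $Q_{j-4}$, and put
$$p(a)=\varphi(a^*)\prod_{d\in W_j}w_d(a_d),\qquad w_d=\frac{M_d}{|B_d|}\mathbf 1_{B_d}.$$
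For admissible $a$ this depends only on $\tau(a)$, and it is at most one by (5.5) below. Take independent Bernoulli variables $\xi_\tau$, one for each type, with $\mathbb E\,\xi_{\tau(a)}=p(a)$. A type is *selected* if $\xi_\tau=1$. Our set is
$$A=\{a\text{ admissible}:\xi_{\tau(a)}=1\}.$$

Let $n$ have level $j$ and put $U=Q_{j-4}$. A *pair for $n$* consists of admissible $a\le b$ with $a+b=n$. It is *regular* if
$$a\ge Q_{j-3}\quad\text{and}\quad\lfloor a/U\rfloor<\lfloor b/U\rfloor.$$
It is *simple* if, for every $d$ in the windows of both $a$ and $b$, the pair $(a_d,b_d)$ is a simple representation of its sum modulo $M_d$. It is *good* if it is regular and simple, and *bad* otherwise. Set
$$S_n=\sum_{\text{good}}\xi_{\tau(a)}\xi_{\tau(b)},\qquad V_n=\sum_{\text{bad}}\xi_{\tau(a)}\xi_{\tau(b)} .$$
Then $2S_n\le r(n)\le2S_n+2V_n$. Sections 6–8 establish that, as $n\to\infty$,
$$\mathbb ES_n\sim F(n)/2, \tag{3.2}$$
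$$S_n/\mathbb ES_n\to1\quad\text{almost surely}, \tag{3.3}$$
$$V_n/F(n)\to0\quad\text{almost surely}. \tag{3.4}$$
Together they prove the main theorem.

**Theorem 2.** *If $F$ satisfies* (F), *then there is a set $A$ of positive integers with $r(n)/F(n)\to1$. In particular, for every $c>0$ there is a set $A$ with*
$$\lim_{n\to\infty}\frac{r(n)}{\log n}=c .$$

The theorem also covers some functions of order $o(\log x)$, for example $F(x)=\sup_{1\le y\le x}\eta(y)\log y$.

## 4. Properties of the colouring

Here we prove (C). Put $m=k^2=1+3+\dots+(2k-1)$ and identify $\mathbb F_q^m$ with $\bigoplus_{i=1}^k\mathbb F_{q^{2i-1}}$. Define
$$H(y)=\sum_{i=1}^k\operatorname{Norm}_{\mathbb F_{q^{2i-1}}/\mathbb F_q}(y_i).$$
Let $\zeta\ne0$, and let $i$ be the largest index with $\zeta_i\ne0$. On $\mathbb F_q$, the function $T\mapsto H(y+T\zeta)$ is given by a polynomial of degree exactly $2i-1$, whose leading coefficient is the norm of $\zeta_i$. This degree is odd, and so is $q$. Therefore
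$$|\{T\in\mathbb F_q:H(y+T\zeta)=H(y-T\zeta)\}|\le2k-1,\qquad\zeta\ne0. \tag{4.1}$$

We transfer $H$ to $\mathbb F_P$ through a lattice. Put $e=2^\ell$ and $b=P^{1/(em)}$, and identify $\mathcal O$ with $\mathbb Z^e$. If a nonzero $\alpha\in\mathcal O$ maps to zero in $\mathbb F_P$, then $\alpha\mathcal O$ has index at least $P$. This index is at most $C|\alpha|^e$, so $|\alpha|\ge P^{1/e}/C$. Likewise, nonzero elements of the kernel $\mathfrak q$ of $\mathcal O\to\mathbb F_q$ have length at least $q^{1/e}/C$.

For a small constant $c_1>0$ there are fewer than $P$ nonzero vectors in $\mathcal O^m$ of length at most $c_1b$. Each has a nonzero image in $\mathbb F_P^m$. A random linear form annihilates a given nonzero image with probability $1/P$, so some form annihilates none of them. We obtain a surjective $\mathcal O$-linear map $\Psi:\mathcal O^m\to\mathbb F_P$ whose kernel $\Gamma$ has no nonzero vector of length at most $c_1b$.

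By Hermite's reduction theorem, a lattice of fixed dimension has a basis whose lengths have product at most a constant times the determinant. The determinant of $\Gamma$ is $P=b^{em}$, so the vectors of such a basis have length at most $Cb$. They span a half-open parallelepiped $\Omega$, which is convex and has diameter at most $C_1b$ for a constant $C_1$. Every $x\in\mathbb F_P$ has exactly one lift $\tilde x\in\Omega\cap\mathcal O^m$.

Partition $\mathbb R^{em}$ into cubes of side $c_2b$, with $c_2$ a small constant. Let $g(x)$ record the cube containing $\tilde x$, the class of $\tilde x$ modulo $2$, and $H(\tilde x\bmod\mathfrak q)$. This uses at most $Cq$ colours. Put
$$Z=\Psi\big(\{\mathbf z\in\mathfrak q^m:|\mathbf z|\le C_1b\}\big),$$
where $\mathfrak q^m$ is the Cartesian power. The points of $\mathfrak q^m$ are $q^{1/e}/C$ apart, and $q^{1/e}\le b$. A volume comparison gives
$$|Z|\le C(b/q^{1/e})^{em}=CPq^{-m}.$$
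A ball of radius $2C_1b$ is covered by $C$ sets of diameter $C_1b$. Hence $Z+Z$ is covered by $C$ translates of $Z$.

Suppose now that $g(x+cz)=g(x-cz)$ for $2k$ elements $c\in\mathcal C$. Write the lifts of $x\pm cz$ as $\mathbf y_c\pm\mathbf z_c$. They agree modulo $2$, so $\mathbf y_c,\mathbf z_c\in\mathcal O^m$, with $\Psi\mathbf y_c=x$ and $\Psi\mathbf z_c=cz$. Convexity gives $\mathbf y_c\in\Omega$, and thus $\mathbf y_c=\tilde x$ for each $c$.

The two lifts also lie in one cube. For two of our elements $c,c'$, the vector $c'\mathbf z_c-c\,\mathbf z_{c'}$ therefore has length at most $Cc_2b$. It belongs to $\Gamma$, so it vanishes if $c_2$ is small enough.

For large $q$, the images $\bar c\in\mathbb F_q$ of the elements of $\mathcal C$ are distinct and nonzero. It follows that $\mathbf z_c\bmod\mathfrak q=\bar c\,\zeta$ for a single vector $\zeta$. The last component of $g$ and (4.1) force $\zeta=0$. Hence $\mathbf z_c\in\mathfrak q^m$ and $cz\in Z$. This proves (C).

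## 5. Properties of the number system

From now on $j\to\infty$, constants may depend on $F$, and all estimates are uniform in $n$ of level $j$. We abbreviate
$$t=t_j,\qquad L=L_j,\qquad\beta=t^{-1/2},\qquad\delta=\delta(j),\qquad\omega=3^{t^2}.$$
By (3.1), $t\le\log j$ and $\delta t^2\to0$. By construction, $L_d\ge d$ and $L_d\ge(1+1/t_d)L_{d-1}$. Thus $L_{j-s}\le2^{-s/t}L$, which gives
$$j=o(L/t),\qquad L_{\lfloor j/2\rfloor}=o(L/t),\qquad j-l_j\le t^2. \tag{5.1}$$

Since $t_{d+1}\le t_d+1$, the sequences $L_{d-1}/t_d$ and $t_d^{-1/2}L_d$ are nondecreasing. As $\log M_d=L_{d-1}/t_d+O(1)$, we have
$$\max_{d\le j}\log M_d\sim L/t,\qquad\log M_{j-s}\sim L/t\quad\text{for fixed }s. \tag{5.2}$$
Also, $l_j$ is nondecreasing, and $L_{d+1}/L_d\to1$ shows that
$$\log Q_{l_{j-s}}\sim\beta L\quad\text{for fixed }s. \tag{5.3}$$

For $j/2<d\le j$ we have $x_d\ge j$, so these digit sets are $\delta$-regular. They include all digits in the windows of levels $j-2$, $j-1$ and $j$. From (D1) and (5.1),
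$$\Pi_j:=\prod_{d\le j}2K_d\le2^jQ_{\lfloor j/2\rfloor}e^{\delta L}=e^{o(L/t)}. \tag{5.4}$$
Since $K_d\ge1$, we have $w_d\le M_d^{1/2}$. For $a$ of level $j$ this gives
$$p(a)\le C(L/a)^{1/2}\prod_{d\in W_j}M_d^{1/2}\le Q_{l_j}^{-1/2}. \tag{5.5}$$

We repeatedly count solutions of $a+b=n$ from the lowest digit upwards. Once the digits below $d$ are fixed, so is $a_d+b_d$ modulo $M_d$. Over the $M_d$ possible pairs $(a_d,b_d)$, each of $w_d(a_d)$ and $w_d(b_d)$ has average one. By (D1), their product has average within $\delta(x_d)$ of one. For $W,W'\subset\{1,\dots,s\}$ and $b\equiv n-a\pmod{Q_s}$, we conclude that
$$\prod_{d\in W\cap W'}(1-\delta(x_d))\le\frac1{Q_s}\sum_{a\bmod Q_s}\prod_{d\in W}w_d(a_d)\prod_{d\in W'}w_d(b_d)\le\prod_{d\in W\cap W'}(1+\delta(x_d)). \tag{5.6}$$
Suppose we retain only the terms for which $(a_d,b_d)$ is not simple at a given $d\in W\cap W'$. Then (D2) replaces the corresponding factor in the upper bound by $\delta(x_d)$.

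The same procedure bounds multiplicities. Fix $n$, $\tau(a)$ and $\tau(b)$. At a digit outside one of the two windows, the types and the lower digits determine $(a_d,b_d)$. At a digit inside both, there are at most two choices. Thus
$$\text{at most }2^{t^2}\text{ pairs for }n\text{ have given types }(\tau(a),\tau(b)). \tag{5.7}$$
A simple pair shares its types with no other pair. Indeed, the first digit at which two such pairs differed would give two representations of one residue with the same colour.

## 6. Proof of (3.2)

We prove (3.2) together with the bound
$$\sum_{\text{bad}}p(a)p(b)\le e^{-\omega}L. \tag{6.1}$$
In a pair for $n$, the level of $b$ is $j-1$ or $j$.

First let $a$ have level $i\le j-3$, and fix the level of $b$. Apply (5.6) with $s=i$, and use $w_d(b_d)\le M_d^{1/2}$ for $i<d\le j-4$. The sum of $p(a)p(b)$ over these pairs is at most
$$\frac{CL\,2^jQ_i}{(Q_{i-1}n)^{1/2}}\Big(\frac{\max(Q_i,U)}{Q_i}\Big)^{1/2}\le CL\,2^j\Big(\frac{M_iQ_{j-3}}{Q_{j-1}}\Big)^{1/2}\le e^{-L/(3t)},$$
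by (5.1) and (5.2). The sum over $i$ is $o(1)$.

Divide the remaining range $Q_{j-3}\le a\le n/2$ among the blocks $[sU,(s+1)U)$. On each block, $a$ has constant level. Applying (5.6) for each possible level of $b$, we see that one block contributes at most
$$CLU(Q_{j-3}n)^{-1/2}=o(1).$$
Discard the blocks that meet $(n/2-U,n/2]$ and any block on which $n-a$ changes level. These are at most three blocks, and all pairs in the other blocks are regular.

On each remaining block $I$, the factor $\varphi(a^*)\varphi(b^*)$ is constant up to $1+o(1)$, by (F). By (5.6) and $\delta t^2\to0$, the block contributes $(1+o(1))\int_I\varphi(x)\varphi(n-x)\,dx$. Hence
$$\sum_{\text{regular}}p(a)p(b)=(1+o(1))\int_{Q_{j-3}/n}^{1/2}\frac{(F(ny)F(n-ny))^{1/2}}{\pi(y(1-y))^{1/2}}\,dy+o(1)\sim\frac{F(n)}2 .$$
The last step is dominated convergence, since $F(ny)/F(n)\le1$ tends to one for each $0<y<1$.

By the remark after (5.6), the regular pairs that are not simple contribute $O(t^2\delta F(n))+o(1)$. The types in a good pair are different, because they record different values of $\lfloor\cdot/U\rfloor$. Thus $\mathbb ES_n=\sum_{\text{good}}p(a)p(b)$, and (3.2) follows. The bad pairs contribute at most $Ct^2\delta L+1$. This gives (6.1), by (3.1) and $L\ge j$.

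## 7. Proof of (3.3)

Let $G_n$ be the graph whose edges are the pairs $(\tau(a),\tau(b))$ with $(a,b)$ good. By Section 5, each edge comes from just one pair, so
$$S_n=\sum_{(\tau,\tau')\in G_n}\xi_\tau\xi_{\tau'} .$$
A regular pair satisfies $2\lfloor a/U\rfloor<\lfloor n/U\rfloor\le2\lfloor b/U\rfloor$. Hence the left vertices $\tau(a)$ are distinct from the right vertices $\tau(b)$. All vertices have level $j-2$, $j-1$ or $j$. By (D3), (5.2) and (5.3), there are at most $e^{2\beta L}$ of them.

We first bound the number of graphs. The set $W=\{d:l_j<d\le j-6\}$ lies in the windows of all three levels. Regularity depends only on the two types. Two types that satisfy it form an edge exactly if there are carries $\iota_0=0,\iota_1,\dots,\iota_{j-1}\in\{0,1\}$, $\iota_j=0$, with the following property. For each $d\le j$, the equation
$$a_d+b_d+\iota_{d-1}=n_d+\iota_dM_d$$
has a solution that agrees with the two types and is simple if $d$ is in both windows.

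For $d\in W$, this condition depends on $n_d$ only through the patterns of $n_d$ and $n_d-1$, and through whether $n_d=0$. The last item accounts for a carry caused by $a_d+b_d=M_d-1$. By (D3), the number of different graphs $G_n$ with $n$ of level $j$ is therefore at most
$$Q_{l_j}\,\frac{Q_j}{Q_{j-6}}\prod_{d\in W}2M_d^{2\delta}\le e^{2\beta L}. \tag{7.1}$$

Fix one graph. A vertex determines the digits of its integers at all places $d\le l_{j-2}$ and $d>j-4$. Counting from the lowest digit, we find that its degree is at most
$$\Pi_j\,\frac{Q_{l_j}}{Q_{l_{j-2}}}\,\frac{Q_{j-4}}{Q_{j-6}}=e^{o(\beta L)} .$$
By (5.3) and (5.5), its expected number of selected neighbours is at most $e^{-\beta L/3}$. Among independent events with total probability $\gamma$, at least $s$ occur with probability at most $\gamma^s$. So, except with probability $e^{2\beta L}e^{-5\beta L}$, every right vertex has fewer than $15$ selected neighbours.

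We use Bernstein's inequality in the following form. If $X$ is a sum of independent variables with values in $[0,\Delta]$ and $\mathbb EX\le\mu$, then
$$\Pr(|X-\mathbb EX|>\epsilon\mu)\le2\exp\big(-\epsilon^2\mu/(3\Delta)\big),\qquad0<\epsilon\le1 .$$
Put $\mu=\mathbb ES_n$, and let $T$ be the conditional expectation of $S_n$ given the left variables. Then $T$ is a linear statistic with mean $\mu$ and coefficients in $[0,1]$. Given the left variables, $S_n$ is linear in the right variables, and its coefficients are the numbers of selected neighbours.

Apply the inequality first to $T$. Then apply it conditionally to $S_n$, on the event that $T\le2\mu$ and all these coefficients are below $15$. This gives
$$\Pr(|S_n-\mu|>3\epsilon\mu)\le e^{-3\beta L}+4\exp(-\epsilon^2\mu/45).$$
By (F) and (3.2), $\mu\ge\beta^{1/2}L/3$. With $\epsilon=\beta^{1/8}$, the right-hand side is at most $2e^{-3\beta L}$ for large $j$.

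Equal graphs give the same random variable. By (7.1), a deviation therefore occurs for some $n$ of level $j$ with probability at most $2e^{-\beta L}$. This is summable in $j$, since $\beta L\ge j/(\log j)^{1/2}$. The Borel–Cantelli lemma proves (3.3).

## 8. Proof of (3.4)

Let $G_n'$ be the undirected graph on types formed by the bad pairs for $n$, with loops allowed. We bound the degrees and the matchings of its subgraph on the selected types.

First fix the type of the smaller member $a$, of level $i$, and the level $j'$ of $b$. There are at most $2K_d$ choices at each $d\in W_i\cap W_{j'}$, and at most $|B_d|=(K_dM_d)^{1/2}$ at each $d\in W_i\setminus W_{j'}$. By (5.4) and (5.5), the sum of $p(b)$ over these pairs is at most
$$C\,\Pi_j(L/n)^{1/2}\prod_{d\in W_i\cup W_{j'}}M_d^{1/2}\le C\,\Pi_j(LU/n)^{1/2}\le e^{-L/t}. \tag{8.1}$$

Next fix the level $j'$ of $b$, put $l=l_{j'}$, and fix the residue of $a$ modulo $Q_l$. The type of $b$ determines these data. At most one such $a$ is smaller than $Q_l$.

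If $a$ has level $i>l$, then all digits $l<d\le i-4$ lie in both windows, because $l_i\le l$. The number of such pairs is at most $\Pi_iQ_i/Q_{i-4}=e^{O(L_i/t_i)}$. By (5.3) and (5.5) at level $i$, their sum of $p(a)$ is at most $\exp(-t_i^{-1/2}L_i/3)$. The definition of $l$ gives $t_i^{-1/2}L_i\ge L_{j-1}/t$. Summing over $i$, we obtain for these pairs
$$\sum_{a\ge Q_l}p(a)\le e^{-L/(5t)}. \tag{8.2}$$

Each set of types counted in (8.1) or (8.2) contains $20t$ selected types with probability at most $e^{-4L}$. As $n$ ranges over level $j$, there are $O(e^{2L})$ such sets. Almost surely, for all large $n$, every vertex of $G_n'$ therefore has $O(t)$ selected neighbours.

The same event controls the loops. If $\tau(a)=\tau(b)$, then $2a\equiv n\pmod{Q_l}$, which leaves at most two residues for each $j'$. So only $O(t)$ loops are selected.

Finally put $s=\lceil4L/\omega\rceil$. Edges without common vertices are selected independently. By (6.1), the probability that $G_n'$ has $s$ disjoint selected edges other than loops is at most
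$$\frac{(e^{-\omega}L)^s}{s!}\le(\omega e^{-\omega})^s\le e^{-3L}.$$
There are at most $e^L$ integers of level $j$, so almost surely this happens for only finitely many $n$.

Every selected edge other than a loop meets a maximal matching of selected edges. Hence, for large $n$, there are $O(ts)$ selected edges, including loops. By (5.7), each comes from at most $2\cdot2^{t^2}$ pairs. Since $L\ge j\ge\omega$, we obtain almost surely
$$V_n=O\big(t\,(2/3)^{t^2}L\big)=o\big(t^{-1/4}L\big).$$
By (F), this is $o(F(n))$. This proves (3.4) and completes the proof of Theorem 2. ∎

## References

[1] Bloom, T. F. Erdős Problem 66. erdosproblems.com/66.

[2] Bombieri, E. (1966). On exponential sums in finite fields. *Amer. J. Math.* **88** 71–105.

[3] Chen, Y.-G. (2008). The analogue of Erdős–Turán conjecture in $\mathbb Z_m$. *J. Number Theory* **128** 2573–2581.

[4] Deng, M., Tidor, J. and Zhao, Y. (2023). Uniform sets with few progressions via colorings. arXiv:2307.06914.

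[5] Ding, Y., Sun, Y.-C. and Zhao, L. (2026). An improved upper bound on the Ruzsa number. arXiv:2607.06167.

[6] Erdős, P. (1956). Problems and results in additive number theory. In *Colloque sur la Théorie des Nombres, Bruxelles, 1955* 127–137.

[7] Erdős, P. and Fuchs, W. H. J. (1956). On a problem of additive number theory. *J. London Math. Soc.* **31** 67–73.

[8] Erdős, P. and Sárközy, A. (1985, 1986). Problems and results on additive properties of general sequences. I, *Pacific J. Math.* **118** 347–357; II, *Acta Math. Hungar.* **48** 201–211.

[9] Erdős, P. and Tetali, P. (1990). Representations of integers as the sum of $k$ terms. *Random Structures Algorithms* **1** 245–261.

[10] Frees, E. W. (1994). Estimating densities of functions of observations. *J. Amer. Statist. Assoc.* **89** 517–525.

[11] Jain, V., Pham, H. T., Sawhney, M. and Zakharov, D. (2024). An explicit economical additive basis. arXiv:2405.08650.

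[12] Kuang, P. and Wang, Y. (2026). Solutions to two problems of Sárközy and Sós on additive representation functions. arXiv:2607.16613.

[13] Ruzsa, I. Z. (1990). A just basis. *Monatsh. Math.* **109** 145–151.

[14] Schick, A. and Wefelmeyer, W. (2013). Uniform convergence of convolution estimators for the response density in nonparametric regression. *Bernoulli* **19** 2250–2276.

[15] Shi, R. and Dong, Y. (2026). An improved upper bound for colorings without symmetrically colored $k$-term arithmetic progressions. Preprint (cited from memory).

[16] Yang, Q.-H. and Zhao, L. (2026). A converse to the Erdős–Fuchs theorem. arXiv:2609.27673.
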